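\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\stephead}[1]{\smallskip\noindent\textit{#1.}}
\newcommand{\df}{\textit}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Global rigidity up to cone angle $2\pi$]{Global rigidity up to cone angle $2\pi$\\ for long Dehn fillings\\ and for geodesics with wide tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K32; Secondary 53C24, 57K35}
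\keywords{Cone manifolds, global rigidity, Dehn filling, drilling, natural maps, volume}

\begin{abstract}
Kojima proved that a closed hyperbolic cone $3$-manifold, singular along a link, is determined by its topology and its cone angles when these are at most $\pi$. The same is expected for angles up to $2\pi$. We prove this, together with existence for every choice of angles, whenever the underlying manifold is hyperbolic and drilling the link adds little volume compared with the depth of the resulting cusps. The theorem covers all but a universally bounded number of Dehn fillings of every one-cusped hyperbolic manifold. It also covers every simple closed geodesic whose length is at most a universal multiple of its tube radius, and hence a lift of any primitive closed geodesic to a suitable finite cover. Nothing is assumed about the geometry of the competing structures. The main step is a tube radius bound for all cone structures on the link at once, which comes from a natural map into a negatively curved branched cover.
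\end{abstract}

\maketitle

\section{Introduction}

By Mostow rigidity~\cite{mostow}, a closed $3$-manifold carries at most one hyperbolic metric. Thurston~\cite{thurston} showed that these isolated metrics become flexible once a cone singularity is allowed along a link. The resulting deformations, in which the cone angle runs between $0$ (a cusp) and $2\pi$ (a smooth metric), are a basic tool for passing between hyperbolic manifolds of different topological types; see~\cite{chk}. One would like to know that Mostow rigidity holds all along the way, so that the topology and the cone angles determine the geometry.

Hodgson and Kerckhoff~\cite{hk98} proved the local form of this statement for cone angles at most $2\pi$. Kojima~\cite{kojima} proved the global form for cone angles at most $\pi$, and Wei\ss~\cite{weiss} extended his theorem to singular graphs. Global rigidity for angles up to $2\pi$ is expected but remains open; see~\cite[\S1]{montcouquiol} and, for a recent statement, \cite[\S2.2]{mwyy}. The difficulty is that strands of the singular locus with angles greater than $\pi$ can collide. Kojima's method is to decrease the angles to zero, and Yoshida~\cite{yoshida} showed that a collision can stop this process.

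There are two established ways to deform through the full range of angles. One is to bound the radius of a tube about the singular locus along the deformation, as Hodgson and Kerckhoff~\cite{hk05,hk08} and Futer, Purcell, and Schleimer~\cite{fps} do for long Dehn fillings and short geodesics. The other is to build the cone manifolds explicitly, as Elzenaar~\cite{elzenaar} does to realise $2$-handle attachments between compression bodies. Both produce a family of cone manifolds. Neither excludes a second structure with the same angles, far from the family, whose singular locus nearly collides with itself. The purpose of this paper is to exclude such structures.

\subsection{The main result}
Let $M$ be a closed, connected, oriented $3$-manifold, and let $\Sigma=\Sigma_1\cup\dots\cup\Sigma_k$ be a link in $M$. We call the pair $(M,\Sigma)$ \df{cone-rigid} if for every $\theta\in(0,2\pi]^k$:
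\begin{itemize}
\item there is a hyperbolic cone structure on $M$ with singular locus $\Sigma$ and cone angle $\theta_j$ along $\Sigma_j$; and
\item any two such structures are related by an isometry which preserves each $\Sigma_j$ and is homotopic to the identity of $M$.
\end{itemize}
For a cusped hyperbolic $3$-manifold $N$ of finite volume, the \df{waist} $w(N)$ is the largest $w$ such that the open horocusps whose boundary tori have systole $w$ are embedded and pairwise disjoint. Shimizu's lemma gives $w(N)\geq1$.

\begin{thm}\label{thm:main}
There is a universal constant $c_1>0$ with the following property. If $M$ and $N=M\setminus\Sigma$ admit complete hyperbolic metrics of finite volume, and
\begin{equation}\label{eq:hyp}
\Vol(N)-\Vol(M)\leq c_1\bigl(1+\log w(N)\bigr),
\end{equation}
then $(M,\Sigma)$ is cone-rigid.
\end{thm}

The hypothesis holds for almost every Dehn filling. The \df{normalised length} $L_j$ of a slope is its length on a cusp torus rescaled to have area $1$. The \df{total normalised length} $L$ of a choice of one slope on each cusp is defined by $L^{-2}=\sum_jL_j^{-2}$.

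\begin{cor}\label{cor:filling}
There is a universal constant $L_0$ such that every Dehn filling of total normalised length at least $L_0$ on an oriented finite volume hyperbolic $3$-manifold, paired with the cores of the filling, is cone-rigid. In particular:
\begin{enumerate}
\item the number of slopes on a one-cusped hyperbolic manifold whose filling is not cone-rigid is universally bounded;
\item there is a universal $q_0$ such that $p/q$ surgery on any hyperbolic knot in $S^3$, paired with its core, is cone-rigid whenever $|q|\geq q_0$.
\end{enumerate}
\end{cor}
\begin{proof}
Hodgson and Kerckhoff~\cite{hk05,hk08} show that for $L\geq7.6$ the filled manifold is hyperbolic, and that the decrease in volume is bounded by a function of $L$ alone which tends to $0$ as $L\to\infty$. So \eqref{eq:hyp} holds for $L\geq L_0$.

For (1), list the primitive vectors of length less than $L_0$ in a lattice of covolume $1$ in angular order. If they represent more than one slope, then consecutive vectors span non-overlapping triangles of area at least $1/2$, so there are at most $2\pi L_0^2$ of them. For (2), the meridian has normalised length less than $7.6$, so the slope $p/q$ has normalised length at least $|q|/7.6$.
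\end{proof}

The existence half of Corollary~\ref{cor:filling} is due to Hodgson and Kerckhoff, whose deformation arguments also give uniqueness among structures with a wide tube and a short singular locus. What is new is uniqueness among all structures.

In Section~\ref{sec:cone} we show that every cone structure with angles at most $2\pi$ has volume at least $\Vol(M)$, and we reduce cone-rigidity to a lower bound on tube radii. In Section~\ref{sec:natural} we prove that a cone structure of volume close to $\Vol(N)$ has tube radius at least $1$, which gives Theorem~\ref{thm:main}. The idea is that a highly branched cover of a cone manifold is negatively curved. It therefore receives a volume-decreasing map from a hyperbolic orbifold close to $N$. Where this map loses little volume it is nearly an isometry, and then its image must avoid the branch locus. A whole cusp torus with this property forms a wall between each singular line and all the others.

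The map is the natural map of Besson, Courtois, and Gallot~\cite{bcg95,bcg99}, which Storm~\cite{storm} has applied to cone manifolds. The principle that near equality of volumes forces near isometry appears in~\cite{bcg95} and in work of Soma~\cite{soma}, of Bessi\`eres, Besson, Courtois, and Gallot~\cite{bbcg}, and of Francaviglia and Savini~\cite{fs}. We need a local version with no lower bound on the curvature of the target, and we prove it as Proposition~\ref{prp:stability}.

\subsection{Relation to drilling and to $2$-handles}
The drilling theorems of~\cite{hk05,hk08,fps} require a short geodesic. The logarithmic term in \eqref{eq:hyp} lets us treat geodesics of any length, as we show in Section~\ref{sec:wide}.

\begin{thm}\label{thm:wide}
There is a universal constant $c>0$ with the following property. Let $\gamma$ be a simple closed geodesic of length $\ell$ and tube radius $R$ in a closed oriented hyperbolic $3$-manifold $M$. If $\ell\leq cR$, then $(M,\gamma)$ satisfies \eqref{eq:hyp}, and so it is cone-rigid.
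\end{thm}

\begin{cor}\label{cor:virtual}
Every primitive closed geodesic in a closed oriented hyperbolic $3$-manifold lifts, with degree one, to a simple geodesic $\gamma'$ in a finite cover $M'$ such that $(M',\gamma')$ is cone-rigid.
\end{cor}
\begin{proof}
The cyclic subgroup $C$ of the geodesic is separable~\cite{hamilton}. By Scott's criterion~\cite{scott}, the closed tube of radius $\ell/c$ about the core of $\HH^3/C$ embeds in a finite cover.
\end{proof}

Our starting point was the paper~\cite{elzenaar}, where the cocore of a $2$-handle is made into a singular arc and the hyperbolic structures are chosen to suit the construction. Doubling gives a counterpart for a prescribed structure.

\begin{cor}\label{cor:handle}
Let $Z$ be a compact oriented hyperbolic $3$-manifold with totally geodesic boundary. Let $\tau$ be a simple geodesic arc, perpendicular to $\partial Z$ at both ends, whose double satisfies the hypothesis of Theorem~\ref{thm:wide}. For each $\theta\in(0,2\pi]$ there is exactly one cone structure on $Z$, up to isometry, with angle $\theta$ along $\tau$ and with totally geodesic boundary perpendicular to $\tau$.
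\end{cor}

We do not settle global rigidity for arbitrary links. Our argument works by ruling out collisions, so it cannot reach examples like Yoshida's. One step uses compactness, and we do not obtain numerical values for the constants.

\section{Cone manifolds and volume}\label{sec:cone}

A \df{cone structure} on $(M,\Sigma)$ is a path metric on $M$ which is hyperbolic on $M\setminus\Sigma$ and which near $\Sigma_j$ has the form
\begin{equation}\label{eq:tube}
dr^2+\sigma^2\sinh^2r\,d\varphi^2+\cosh^2r\,dz^2,\qquad \varphi\in\R/2\pi\Z,
\end{equation}
with $\sigma=\theta_j/2\pi$. Its \df{tube radius} is the largest $R$ for which these coordinates are valid on disjoint embedded tubes $\{r<R\}$. We use the bilipschitz topology on cone structures, and isotopies always preserve $\Sigma$. The complement of the singular locus of a cone structure, and in particular of a geodesic link, admits a complete hyperbolic metric of finite volume~\cite[\S1.2]{kojima}. We write $N$ for $M\setminus\Sigma$ with this metric.

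Let $\OO_n$ be the orbifold with underlying space $M$ and with singular locus $\Sigma$ of order $n$. By Thurston's Dehn surgery theorem~\cite{thurston}, $\OO_n$ is hyperbolic for large $n$ and $\Vol(\OO_n)\to\Vol(N)$. Moreover every compact subset of $N$ embeds in $\OO_n\setminus\Sigma$, for large $n$, by maps which are isotopic to the inclusion and whose pullback metrics converge smoothly to that of $N$.

\subsection{Smoothing}
If $\sigma$ is a function of $r$, the curvature operator of \eqref{eq:tube} is diagonal, and the coordinate planes have curvatures
\begin{equation}\label{eq:curv}
-1,\qquad -1-\frac{\sigma'}{\sigma}\tanh r,\qquad -1-\frac{(\sigma'\sinh^2r)'}{\sigma\sinh^2r}.
\end{equation}

\begin{lem}\label{lem:smooth}
Let $\lambda,\kappa,\delta>0$. There is a smooth monotone function $\sigma$, equal to $1$ near $r=0$ and to $\lambda$ for $r\geq\delta$, such that \eqref{eq:tube} has curvature at least $-1-\kappa$ if $\lambda\leq1$, and at most $-1+\kappa$ if $\lambda\geq1$. For fixed $\kappa,\delta$ and for $\lambda$ in a compact set, the curvatures can be taken uniformly bounded.
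\end{lem}
\begin{proof}
Let $\psi$ be a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\chi\geq0$ be smooth, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. For small $t>0$ define $\sigma$ by $\sigma(0)=1$ and
\[
\sigma'(r)\sinh^2r=(\lambda-1)\,m_t\,\psi(r/t)\,\chi(r),\qquad \frac1{m_t}=\int_0^\delta\frac{\psi(r/t)\chi(r)}{\sinh^2r}\,dr .
\]
The second curvature in \eqref{eq:curv} lies on the correct side of $-1$, and so does the third when $r\leq\delta/2$. For $r\geq\delta/2$ the third differs from $-1$ by $O(m_t)$, and $m_t\to0$ as $t\to0$. One value of $t$ serves for all $\lambda$ in a compact set.
\end{proof}

We use the following theorem of Perelman~\cite{perelman}; see also~\cite{ast}. If $W$ is a closed hyperbolic $3$-manifold, then every metric on $W$ with scalar curvature at least $-6$ has volume at least $\Vol(W)$. It has a standard integral form: for any metric $g$ on $W$, with scalar curvature $S$ and $S_-=\max(-S,0)$,
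\begin{equation}\label{eq:perelman}
\Vol(W)\leq\int_W(S_-/6)^{3/2}\,dv_g .
\end{equation}
Indeed, $W$ has no metric of nonnegative scalar curvature, so some conformal metric $\hat g=v^4g$ has scalar curvature $-6$. H\"older's inequality then gives
\[
-6\Vol(\hat g)=\int_W\bigl(8|\nabla v|^2+Sv^2\bigr)\,dv_g\geq-\|S_-\|_{3/2}\Vol(\hat g)^{1/3}.
\]

Estimates like the next two are known; compare~\cite{storm} for the first and~\cite{ast,viaggi} for the second.

\begin{lem}\label{lem:volumes}
Suppose that $M$ is hyperbolic.
\begin{enumerate}
\item Every cone structure $X$ on $(M,\Sigma)$ with angles at most $2\pi$ satisfies $\Vol(X)\geq\Vol(M)$.
\item If $\Sigma$ is geodesic in $M$, with length $\ell$ and tube radius at least $1$, then $\Vol(N)\leq\Vol(M)+C_1\ell$ for a universal constant $C_1$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), smooth $X$ by Lemma~\ref{lem:smooth}, apply \eqref{eq:perelman}, and let $\kappa,\delta\to0$.

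For (2), fix a smooth $\chi\colon[0,1]\to[0,1]$ equal to $0$ on $[0,1/2]$ and to $1$ near $1$. In the tubes of radius $1$, replace the metric of $M$ by \eqref{eq:tube} with $\sigma=1/n+(1-1/n)\chi^4$. This gives a smooth orbifold metric on $\OO_n$. Since $\sigma\geq\chi^4$, we have $|\sigma'|+|\sigma''|=O(\sigma^{1/2})$ uniformly in $n$. By \eqref{eq:curv} we get $S_-=O(\sigma^{-1/2})$, so $S_-^{3/2}\sigma$ is universally bounded. Applying \eqref{eq:perelman} to a finite manifold cover gives $\Vol(\OO_n)\leq\Vol(M)+C_1\ell$. Now let $n\to\infty$.
\end{proof}

\subsection{From tubes to rigidity}
The local rigidity theorem of Hodgson and Kerckhoff~\cite{hk98} says that near a cone structure with angles at most $2\pi$, the cone structures up to isotopy are parametrised homeomorphically by their angles. The following continuation argument is modelled on those of~\cite{kojima,hk05}.

\begin{prp}\label{prp:lift}
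Suppose that $M$ and $N$ are hyperbolic, and that every cone structure on $(M,\Sigma)$ with angles at most $2\pi$ has tube radius at least $1$. Then every path in $(0,2\pi]^k$ lifts, uniquely up to isotopy, to a path of cone structures with any prescribed initial structure having the initial angles. Moreover $(M,\Sigma)$ is cone-rigid.
\end{prp}
\begin{proof}
\stephead{Step 1} We show that a sequence $X_i$ of cone structures with angles in a compact subset of $(0,2\pi]^k$ has a subsequence which converges after a change of markings.

Fix $n$ such that $\OO_n=\HH^3/\Gamma$ is hyperbolic and $n$ times each cone angle is at least $2\pi$. Let $W$ be a finite regular manifold cover of $\OO_n$. Lift $X_i$ to $W$ and smooth it by Lemma~\ref{lem:smooth} with $\kappa=\delta=1/2$. The resulting metrics have curvature in a fixed interval $[-C,-1/2]$. By a theorem of Belegradek~\cite{belegradek}, closed Riemannian manifolds of a fixed dimension at least $3$, with fixed fundamental group and with curvature in a fixed compact negative interval, form a precompact class in the Lipschitz topology. So our metrics have bounded diameter and volume, and systole bounded below.

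Consequently the lengths of the singular curves of $X_i$ are bounded above and below. The injectivity radius of $X_i$ outside the tubes of radius $3/4$ is also bounded below. Indeed, an element of $\Gamma$ of infinite order has a bounded power in $\pi_1(W)$. A nontrivial element of finite order is a rotation about a lift of $\Sigma$, and it moves points at distance at least $3/4$ from that lift by a definite amount.

After passing to a subsequence, the complements of the tubes of radius $3/4$ therefore converge smoothly. The tubes of radius $1$ converge as well, because they are determined by their angles, lengths, and twists. The two limits agree on their overlap, and together they form a limiting cone manifold.

\stephead{Step 2} Given two lifts of a path, the set of times at which they are isotopic is open by local rigidity and closed by the Arzel\`a--Ascoli theorem. So lifts are unique. They exist for a short time by local rigidity. If a lift is defined on $[0,t_*)$, Step~1 gives a limit along some sequence $t_i\to t_*$. For large $i$ the structure at time $t_i$ lies, after a change of marking, in the local family about this limit. That family continues the lift up to and beyond $t_*$.

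\stephead{Step 3} Join $\theta$ to $(2\pi/n,\dots,2\pi/n)$ by a segment. Lifting it from the hyperbolic structure on $\OO_n$ gives a structure with angles $\theta$. Conversely, two structures with angles $\theta$ deform along the segment to two hyperbolic structures on $\OO_n$. By Mostow rigidity these are related by an isometry $g$ inducing an inner automorphism of $\Gamma$. Such a $g$ preserves each $\Sigma_j$, and it is homotopic to the identity of the aspherical manifold $M$. By uniqueness of lifts, the two original structures are related by an isometry isotopic to $g$.
\end{proof}

\section{Natural maps and tubes}\label{sec:natural}

\subsection{Natural maps}\label{sec:maps}
In this subsection $\Gamma$ is any cocompact Kleinian group. It acts properly and cocompactly by isometries on a complete simply connected Riemannian $3$-manifold $Y$ of curvature at most $-1$, and $f\colon\HH^3\to Y$ is an equivariant homeomorphism. \emph{No constant in this subsection depends on $\Gamma$, $Y$, or $f$.}

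We recall the construction of~\cite{bcg95,bcg99} in a convenient form. For $z\in\HH^3$ put
\[
a_z(x)=\log\cosh d(x,z),\qquad b_z(y)=\log\cosh d(y,f(z)).
\]
These smooth functions have gradients of norm less than $1$. The upper curvature bound gives
\begin{equation}\label{eq:hess}
\Hess b_z\geq I-db_z\otimes db_z>0,
\end{equation}
where $I$ denotes the metric. Fix $s\in(2,5/2]$. Let $\mu_x$ be the probability measure on $\HH^3$ proportional to $e^{-sa_z(x)}\,dz$; the normalising factor does not depend on $x$. Define $F(x)$ to be the minimum point of the proper, strictly convex function
\[
y\longmapsto\int b_z(y)\,d\mu_x(z).
\]
The Hessians of the $b_z$ are bounded, because $Y$ has bounded curvature. So the implicit function theorem shows that $F\colon\HH^3\to Y$ is $C^1$. It is equivariant, and hence surjective, since it induces a homotopy equivalence between closed manifold covers of the quotients.

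On $T_{F(x)}Y$ consider the forms
\[
H=\int db_z\otimes db_z\,d\mu_x,\qquad K=\int\Hess b_z\,d\mu_x\geq I-H .
\]
Differentiating the equation $\int db_z\,d\mu_x=0$ gives
\begin{equation}\label{eq:dF}
K(dF\,v,\cdot)=s\int da_z(v)\,db_z(\cdot)\,d\mu_x .
\end{equation}
Rotational symmetry gives $\int da_z(v)^2\,d\mu_x\leq|v|^2/3$, and so
\begin{equation}\label{eq:cs}
|K(dF\,v,v')|\leq\frac{s}{\sqrt3}\,|v|\,H(v',v')^{1/2}.
\end{equation}

Let $e_1,e_2,e_3$ be the elementary symmetric functions of the eigenvalues of $H$, and put $h=\sqrt{e_3}$. Then $e_1\leq1$, so $3\sqrt3\,h\leq1$. Since $e_2\geq\sqrt{3e_1}\,h$ and $1-e_1\geq(1-\sqrt{e_1})\sqrt3\,h$, we have
\[
\det K\geq\det(I-H)=1-e_1+e_2-e_3\geq h(\sqrt3-h).
\]
By \eqref{eq:cs}, $|\Jac F|\det K\leq(s/\sqrt3)^3h$. Therefore
\begin{equation}\label{eq:jac}
|\Jac F|\leq\frac{s^3}{9-3\sqrt3\,h}\leq\frac{s^3}{8}<2 .
\end{equation}

We call $E=s^3/8-|\Jac F|\geq0$ the \df{defect}. It is $\Gamma$-invariant, and surjectivity gives
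\begin{equation}\label{eq:total}
\int_{\HH^3/\Gamma}E\leq\frac{s^3}{8}\Vol(\HH^3/\Gamma)-\Vol(Y/\Gamma).
\end{equation}
If $E(x)$ is small, then by \eqref{eq:jac} the eigenvalues of $H$ have product close to $1/27$. Their sum is at most $1$, so $H$ is close to $I/3$. Fix a universal $\epsilon_0>0$ such that $E(x)\leq\epsilon_0$ implies $H\leq I/2$. We call a point with $E(x)\leq\epsilon_0$ \df{regular}. Put $\rho=1/200$.

\begin{lem}\label{lem:lipschitz}
If $p$ is regular and $q$ is any point with $d(p,q)\leq\rho$, then $d(F(p),F(q))\leq192\,d(p,q)$.
\end{lem}
\begin{proof}
Put $d=d(p,q)$. Let $y(t)$ be a unit speed geodesic ray from $F(p)$, and put $\beta_z=db_z(y'(0))$. By \eqref{eq:hess} the function $e^{b_z(y(t))}$ is at most its own second derivative, so
\[
\int\bigl(b_z(y(t))-b_z(y(0))\bigr)\,d\mu_q\geq G(t):=\int\log(\cosh t+\beta_z\sinh t)\,d\mu_q .
\]
We know that $\int\beta_z\,d\mu_p=0$ and $\int\beta_z^2\,d\mu_p\leq1/2$. The density of $\mu_q$ with respect to $\mu_p$ lies between $e^{-3d}$ and $e^{3d}$. Hence $G'(0)\geq-4d$, and for $0\leq t\leq1$
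\[
G''(t)=\int\frac{1-\beta_z^2}{(\cosh t+\beta_z\sinh t)^2}\,d\mu_q\geq\frac{e^{-3d}}{2e^2}\geq\frac1{24}.
\]
Thus $G(t)\geq-4dt+t^2/48$ on $[0,1]$. Since $G$ is convex, $G(0)=0$, and $192d<1$, it follows that $G(t)>0$ for every $t>192d$. For such $t$ the point $y(t)$ is not $F(q)$.
\end{proof}

\begin{prp}\label{prp:stability}
For all $D,\eta>0$ there is $\epsilon>0$ with the following property. If $s<2+\epsilon$ and $B\subset\HH^3$ is a closed ball of radius $D$ with $\int_BE<\epsilon$, then
\[
\bigl|d(F(p),F(q))-d(p,q)\bigr|\leq\eta\qquad\text{for all }p,q\in B .
\]
\end{prp}
\begin{proof}
Suppose not, and take counterexamples $F_i$, $p_i$, $q_i$ with $\epsilon_i\to0$. The groups and targets vary, but we may assume that the ball $B$ is fixed.

\stephead{Step 1} Let $B_i\subset B$ be the set where $E\leq\sqrt{\epsilon_i}$. Then $\Vol(B\setminus B_i)\leq\sqrt{\epsilon_i}$, so every point of $B$ is within $o(1)$ of $B_i$. For large $i$ the points of $B_i$ are regular. By Lemma~\ref{lem:lipschitz} we may assume that $p_i,q_i\in B_i$, at the cost of errors $o(1)$.

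The restriction $F_i|_{B_i}$ is $400$-Lipschitz for large $i$. For pairs at distance at most $\rho$ this is Lemma~\ref{lem:lipschitz}. For other pairs, divide the segment between them into pieces of length between $\rho/4$ and $\rho/2$, move the division points by at most $\rho/8$ into $B_i$, and apply the lemma to each piece.

\stephead{Step 2} Uniformly on $B_i$ we have $H=I/3+o(1)$, and hence $K\geq2I/3-o(1)$. Taking $v'=dF_i\,v$ in \eqref{eq:cs} gives $\|dF_i\|\leq1+o(1)$. Since $|\Jac F_i|\to1$, all three singular values of $dF_i$ tend to $1$. Put $u_z=b_z\circ F_i-a_z$. For a unit vector $v$ at $x\in B_i$, equation \eqref{eq:dF} gives
\begin{equation}\label{eq:meansquare}
\int du_z(v)^2\,d\mu_x\leq H(dF_i\,v,dF_i\,v)-\frac2sK(dF_i\,v,dF_i\,v)+\frac13\leq o(1).
\end{equation}

\stephead{Step 3} We record an elementary principle. Let $\lambda\geq0$, and let $u_i$ be locally Lipschitz functions on $B$ which are $401$-Lipschitz on $B_i$ and satisfy $\int_{B_i}(|du_i|-\lambda)_+\to0$. Then
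\begin{equation}\label{eq:principle}
|u_i(p_i)-u_i(q_i)|\leq\lambda\,d(p_i,q_i)+o(1).
\end{equation}
To see this, extend $u_i|_{B_i}$ to a $401$-Lipschitz function $\tilde u_i$ on $B$. We have $d\tilde u_i=du_i$ almost everywhere on $B_i$, so $\int_B(|d\tilde u_i|-\lambda)_+\to0$. Modulo constants, every subsequence of the $\tilde u_i$ has a uniformly convergent subsequence. By weak lower semicontinuity the limit has gradient at most $\lambda$, so it is $\lambda$-Lipschitz on the convex set $B$.

Applying \eqref{eq:principle} with $\lambda=1$ and $u_i=d(F_i(p_i),F_i(\cdot))$ gives
\[
d(F_i(p_i),F_i(q_i))\leq d(p_i,q_i)+o(1).
\]

\stephead{Step 4} Let $Z_i$ be the set of $z$ with $a_z(q_i)-a_z(p_i)\geq d(p_i,q_i)-\eta/2$. By the law of cosines, $Z_i$ contains every $z$ with $\tanh d(p_i,z)\cos\omega\geq e^{-\eta/2}$, where $\omega$ is the angle at $p_i$ between $z$ and the direction opposite to $q_i$. So $\mu_{p_i}(Z_i)$ is bounded below.

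We have $\mu_{p_i}\leq e^{6D}\mu_x$ for all $x\in B$. By \eqref{eq:meansquare} and Fubini's theorem there are therefore points $z_i\in Z_i$ with $\int_{B_i}|du_{z_i}|^2\to0$. Applying \eqref{eq:principle} to $u_{z_i}$ with $\lambda=0$ gives
\[
d(F_i(p_i),F_i(q_i))\geq b_{z_i}(F_i(q_i))-b_{z_i}(F_i(p_i))\geq d(p_i,q_i)-\eta/2-o(1).
\]
Together with Step~3, this contradicts the choice of $p_i$ and $q_i$.
\end{proof}

\subsection{The branched cover}
We now choose the target.

\begin{cons}\label{cons:target}
Let $X$ be a cone structure on $(M,\Sigma)$, and let $\Delta>\Vol(N)-\Vol(X)$. Take $n\geq2$ so large that $\OO_n=\HH^3/\Gamma$ is hyperbolic, that $\Vol(\OO_n)-\Vol(X)<\Delta$, and that $n\theta_j\geq3\pi$ for all $j$. Any larger $n$ will do as well.

Lift the metric of $X$ to the universal orbifold cover of $\OO_n$. The result $\tilde X$ is complete and simply connected, with cone angles $n\theta_j\geq3\pi$. It is therefore a $\mathrm{CAT}(-1)$ space in which geodesics can be extended~\cite[Chapters~II.4 and~II.5]{bh}. Smooth $\tilde X$ equivariantly by Lemma~\ref{lem:smooth}, and multiply the metric tensor by $1-\kappa$. We obtain a manifold $Y$ and a homeomorphism $f\colon\HH^3\to Y$ as in Section~\ref{sec:maps}. We call the lifts of $\Sigma$ to $\HH^3$ \df{axes}, and their images under $f$ \df{cores}.

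For $\kappa$, $\delta$, and $s-2$ small enough, the following hold.
\begin{enumerate}
\item[(a)] $\int_{\OO_n}E<\Delta$.
\item[(b)] Distances in $Y$ are at most the corresponding distances in $\tilde X$.
\item[(c)] Every point of a core is within distance $1$ of each of three points which are pairwise at least $1.99$ apart.
\end{enumerate}
Here (a) follows from \eqref{eq:total}, and (b) holds because $\sigma\leq\lambda$ in Lemma~\ref{lem:smooth}. For (c), take three geodesics of length $1$ in $\tilde X$ which leave the point perpendicularly to the singular line, at mutual angles at least $\pi$. Their endpoints are pairwise at distance $2$ in $\tilde X$. A geodesic of $Y$ of length at most $2$ meets a number of smoothing tubes which is bounded independently of $\delta$. Rerouting it along the core of each such tube adds at most $2\delta$ per tube, and produces a path whose length is not affected by the smoothing. So (c) holds for small $\kappa$ and $\delta$.
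\end{cons}

Let $\epsilon_1$ be the universal constant given by Proposition~\ref{prp:stability} for $D=10$ and $\eta=1/100$. From now on we also require $s<2+\epsilon_1$.

\begin{lem}\label{lem:avoid}
If $\int_{B(x,10)}E<\epsilon_1$, then $F(x)$ is at distance more than $1$ from every core.
\end{lem}
\begin{proof}
Let $B$ be the closed ball of radius $10$ about $x$. On $B$ the map $F$ changes distances by at most $\eta=1/100$. We first show that $F(B)$ contains $B(F(x),9)$.

Identify $\HH^3$ with the Klein ball in $\R^3$, in which hyperbolic balls are convex. Cover $F(B)$ by finitely many balls $B(F(p_m),\eta)$ with $p_m\in B$, and take a subordinate partition of unity $\psi_m$ on $F(B)$. Extend $\Pi=\sum_m\psi_mp_m$ continuously to a map $Y\to\R^3$. Then $d(\Pi F(p),p)\leq2\eta$ on $B$, so $\deg(\Pi F,B,x)=1$. The product formula for the Brouwer degree~\cite[\S5]{deimling} reads
\[
\deg(\Pi F,B,x)=\sum_\Omega\deg(F,B,\Omega)\deg(\Pi,\Omega,x),
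\]
where $\Omega$ runs over the bounded components of $Y\setminus F(\partial B)$. So some $\Omega$ is contained in $F(B)$ and contains a point $y$ with $\Pi(y)=x$. Writing $y=F(p)$ gives $d(p,x)\leq2\eta$, and hence $d(y,F(x))\leq3\eta$. The ball $B(F(x),9)$ is connected, contains $y$, and misses $F(\partial B)$. It therefore lies in $\Omega\subset F(B)$.

Suppose now that a core passes within distance $1$ of $F(x)$. By (c) there are points $p_0,\dots,p_3\in B$ such that $p_1,p_2,p_3$ are within $1.01$ of $p_0$ and pairwise at least $1.98$ apart. Two of them subtend an angle at most $2\pi/3$ at $p_0$. The distance $d$ between these two satisfies $\cosh d\leq\cosh^2(1.01)+\frac12\sinh^2(1.01)$, so $d<1.81$. This is a contradiction.
\end{proof}

Fix an axis $A$, with stabiliser $P\cong\Z\oplus\Z/n$. The group $P$ acts freely away from $A$ and $f(A)$, and both
\[
V=(\HH^3\setminus A)/P\qquad\text{and}\qquad V'=(Y\setminus f(A))/P
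\]
are homeomorphic to $T^2\times\R$.

\begin{lem}\label{lem:wall}
Let $S\subset V$ be a closed oriented surface representing a generator of $H_2(V)$, and suppose that $F$ maps $S$ into $V'$. Then $F(S)$ meets every proper path joining the two ends of $V'$.
\end{lem}
\begin{proof}
The coverings with deck group $P$ define maps from $V$ and $V'$ to the classifying space of $P$. Since $F$ is equivariant, $[S]$ and $F_*[S]$ have the same image in $H_2(P)=P\wedge P\cong\Z/n$. The map $\pi_1(V)=\Z^2\to P$ is onto, so this image is a generator. Hence $F_*[S]\neq0$ in $H_2(V')$, and it has nonzero intersection number with the path.
\end{proof}

Distinct axes are never asymptotic, since they are lifts of closed geodesics in a compact quotient. So the distance to $A$ tends to infinity along any other axis, and likewise for cores.

\subsection{Proof of Theorem~\ref{thm:main}}
The tube estimate places no restriction on the cone angles.

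\begin{thm}\label{thm:tube}
There is a universal constant $c_1>0$ such that every cone structure $X$ on $(M,\Sigma)$ with
\[
\Vol(N)-\Vol(X)\leq c_1\bigl(1+\log w(N)\bigr)
\]
has tube radius at least $1$.
\end{thm}
\begin{proof}
Write $w=w(N)$, and apply Construction~\ref{cons:target} with $\Delta=2c_1(1+\log w)$.

\stephead{Step 1} We find a torus in each cusp near which the defect is small. In the $j$th cusp of $N$, let $T(t)$ be the horospherical torus with systole $e^t$, for $t<\log w$. The parameter $t$ measures distance along the cusp. Put $m=\lfloor(\log w)/24\rfloor$, so that $m+1\geq(1+\log w)/25$. The $m+1$ slabs
\[
24(i-1)<t<24i,\qquad i=0,\dots,m,
\]
are disjoint. The middle torus of each slab is at distance $12$ from the boundary of the slab, and the injectivity radius along it is bounded below by a universal constant.

Take $n$ so large that all the slabs embed almost isometrically in $\OO_n\setminus\Sigma$. If $x\in\HH^3$ lies over a middle torus, then $B(x,10)$ projects into the corresponding slab. By the injectivity radius bound, the projection has multiplicity at most a universal constant $C_2$. By (a), the integral of $E$ over one of the slabs is less than $\Delta/(m+1)\leq50c_1$. Let $T_j\subset\OO_n$ be the middle torus of that slab.

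Now set $c_1=\epsilon_1/(50C_2)$. By Lemma~\ref{lem:avoid}, $F$ sends every point over $T_j$ to a point at distance more than $1$ from every core.

\stephead{Step 2} Let $A$ be an axis over $\Sigma_j$, and let $A'$ be any other axis. The torus $T_j$ bounds a regular neighbourhood of $\Sigma_j$, so it lifts to a torus $S\subset V$ which generates $H_2(V)$. By Step~1, $F$ maps $S$ into $V'$.

Follow a shortest segment from $f(A)$ to $f(A')$, and then continue along $f(A')$ to infinity. This projects to a proper path joining the ends of $V'$, so it meets $F(S)$ by Lemma~\ref{lem:wall}. By Step~1 the meeting point lies on the segment, at distance more than $1$ from both of its ends.

Thus distinct cores are more than $2$ apart. By (b), so are distinct singular lines in $\tilde X$. As $\tilde X$ is $\mathrm{CAT}(-1)$, their neighbourhoods of radius $1$ are disjoint standard tubes. These descend to the required tubes in $X$.
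\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Let $X$ be any cone structure on $(M,\Sigma)$ with angles at most $2\pi$. By Lemma~\ref{lem:volumes}(1) and \eqref{eq:hyp}, it satisfies the hypothesis of Theorem~\ref{thm:tube}. So it has tube radius at least $1$, and Proposition~\ref{prp:lift} applies.
\end{proof}

\section{Geodesics with wide tubes}\label{sec:wide}

In Section~\ref{sec:natural} a deep cusp of $N$ produced a tube in $X$. To prove Theorem~\ref{thm:wide} we need a converse, in which a wide tube of $M$ produces a deep cusp of $N$. Put $\ell_0=\min(1,c_1/C_1)$.

\subsection{The waist of the drilled manifold}

\begin{prp}\label{prp:waist}
There are universal constants $c_2,c_3,R_0>0$ with the following property. Let $\gamma$ be a simple closed geodesic in a closed oriented hyperbolic manifold $M$, with length at least $\ell_0$ and tube radius $R\geq R_0$, and let $N=M\setminus\gamma$. If $\Vol(N)-\Vol(M)<c_2R$, then $\log w(N)\geq c_3R$.
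\end{prp}
\begin{proof}
Regard $M$ as a cone structure with angle $2\pi$ along $\gamma$, and apply Construction~\ref{cons:target} with $\Delta=c_2R$. Take $\delta<1$, and take $\kappa$ so small that the tube still has radius at least $R-1$ after rescaling. We assume $R_0\geq40$. Let $r$ denote the distance to the core in $Y/\Gamma$. Fix an axis $A$ and put
\[
u(x)=d(F(x),f(A)).
\]
The map $F$ sends each axis into the corresponding core, since both are fixed sets of the same rotation. It is also a quasi-isometry. So $u$ vanishes on $A$, descends to a proper function on $\HH^3/P$, and exceeds $R$ on every other axis.

\stephead{Step 1} We choose shells over which the defect is small. Put $m=\lfloor(R-7)/10\rfloor\geq R/20$. The shells $Z_i=\{|r-10i|<5\}$, for $i=1,\dots,m$, have disjoint preimages in $\OO_n$. By (a), at least half of the indices satisfy
\begin{equation}\label{eq:shell}
\int_{F^{-1}(Z_i)}E\leq40c_2 .
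\end{equation}
Fix such an index $i$.

A nontrivial element of $\Gamma$ moves each point of $Y$ over $Z_i$ by at least $\ell_0/2$. Indeed, a shorter path to a translate would project to an essential loop in the region $4<r<R-1$, and every essential loop in that region is longer than $\ell_0/2$.

Let $p$ be a regular point with $|u(p)-10i|\leq2$. Lemma~\ref{lem:lipschitz} shows that
\begin{equation}\label{eq:thick}
d(p,gp)\geq\ell_0/400\qquad\text{for all }g\in\Gamma\setminus\{1\},
\end{equation}
and that $B(p,\rho)$ projects into $F^{-1}(Z_i)$. By \eqref{eq:thick} the projection has universally bounded multiplicity. So if $c_2$ is small, \eqref{eq:shell} implies that every open ball of radius $\rho/4$ inside $B(p,\rho)$ contains a regular point.

Let $U\subset\HH^3$ be the set of points at distance less than $\rho/4$ from a regular point. We have shown that if $q\in U$ and $|u(q)-10i|\leq1$, then $B(q,\rho/2)\subset U$. Hence, for $|t-10i|\leq1$, the set $U$ meets $u^{-1}(t)$ in a subset which is both open and closed.

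\stephead{Step 2} Let $\alpha$ be a path from $A$ to another axis $A'$, with interior disjoint from the axes. We claim that $\alpha$ contains a point $q_i\in U$ with $|u(q_i)-10i|\leq1$.

By \eqref{eq:shell} and \eqref{eq:jac}, the non-regular points of $F^{-1}(Z_i)$ have image of volume at most $80c_2/\epsilon_0$. The shell $\{|r-10i|<1\}$ has volume more than $\ell_0$. So if $c_2$ is small, this shell contains a point $y$ all of whose preimages are regular. Put $t=r(y)$, and regard $y$ as a point of $V'$ at distance $t$ from $f(A)/P$.

By Step~1, the compact set $u^{-1}(t)\subset V$ is a disjoint union of compact sets $K_1$ and $K_2$, where $K_1$ lies in $U$ and $K_2$ misses $U$. The set $F(K_2)$ lies in the torus at distance $t$ from $f(A)/P$, and it misses $y$. So $F$ maps a neighbourhood of $K_2$ into the complement in $V'$ of the radial ray through $y$.

Extend $\alpha$ along $A'$ to a proper path joining the ends of $V$, and suppose that this path misses $K_1$. Take a regular level set, at a value close to $t$, of a close smooth approximation to $u$. It is a closed surface, arbitrarily near $K_1\cup K_2$, which separates the ends of $V$. Some component $S$ of it generates $H_2(V)$. This component meets the path, so it lies near $K_2$. Then $F(S)$ misses the radial ray through $y$, contrary to Lemma~\ref{lem:wall}.

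Thus the path meets $K_1$. It does so on $\alpha$, because $u>R$ on $A'$. This proves the claim.

\stephead{Step 3} We choose $\alpha$. The maximal cusp of $N$ has systole $w=w(N)$ and is tangent to itself. Take the geodesic perpendicular to its boundary at a point of tangency, and cut off both ends where the cusp torus has systole $\ell_0/1000$. For large $n$ this arc transfers to $\OO_n\setminus\gamma$, and lifts to a path $\alpha_0\subset\HH^3$ of length at most
\begin{equation}\label{eq:arc}
2\log w+2\log(1000/\ell_0)+1 .
\end{equation}
The two ends of the arc determine peripheral subgroups of $\pi_1(N)$ which do not commute. For large $n$ their images in $\Gamma$ stabilise distinct axes, which we take as $A$ and $A'$. Form $\alpha$ by joining the ends of $\alpha_0$ perpendicularly to these axes.

For large $n$, some nontrivial element of the stabiliser of $A$ moves every point within $\rho$ of the first end of $\alpha_0$ by less than $\ell_0/400$. Its displacement is an increasing function of the distance from $A$. So the same holds within $\rho$ of the whole perpendicular to $A$, and likewise at the other end.

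Each $q_i$ is within $\rho/4$ of a regular point $p_i$ with $|u(p_i)-10i|\leq2$. By \eqref{eq:thick}, $q_i$ must therefore lie on $\alpha_0$. By Lemma~\ref{lem:lipschitz} the points $p_i$ are more than $\rho$ apart, so the points $q_i$ are more than $\rho/2$ apart. There are at least $R/40$ of them. Hence \eqref{eq:arc} is at least $(R/40-1)\rho/2$, which proves the proposition when $R_0$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wide} and Corollary~\ref{cor:handle}}

\begin{proof}[Proof of Theorem~\ref{thm:wide}]
If $R<1$, then $\ell<c$, and for small $c$ this contradicts the Margulis lemma. So $R\geq1$, and Lemma~\ref{lem:volumes}(2) gives $\Vol(N)-\Vol(M)\leq C_1\ell$.

If $\ell\leq\ell_0$, this is at most $c_1$, and \eqref{eq:hyp} holds. Otherwise $R\geq\ell_0/c$. Choose $c$ so that $\ell_0/c\geq R_0$ and $C_1c<\min(c_2,c_1c_3)$. Then Proposition~\ref{prp:waist} applies, and
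\[
\Vol(N)-\Vol(M)\leq C_1cR\leq c_1c_3R\leq c_1\log w(N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:handle}]
We first note that an isometry of a closed cone manifold which is isotopic to the identity is the identity. Otherwise a nontrivial isometry of $\HH^3$ would centralise the holonomy group, which would then preserve a point, a line, or an ideal point. Take the gradient of $\log\cosh$ of the distance to that point or line, or the gradient of a Busemann function. It gives a bounded vector field of positive divergence on the nonsingular part. This contradicts Stokes' theorem, since the boundaries of thin tubes have arbitrarily small area.

By Theorems~\ref{thm:wide} and~\ref{thm:tube} and Lemma~\ref{lem:volumes}(1), Proposition~\ref{prp:lift} applies to the double of $(Z,\tau)$. Let $X_t$ be a lifted path such that the doubling reflection $\iota$ is an isometry of $X_0$. Then $\iota^*X_t$ is another lift with the same initial point, so $X_t$ has an isometry $\iota_t$ isotopic to $\iota$. By the first paragraph $\iota_t$ is unique and is an involution. It is therefore continuous in $t$, by the Arzel\`a--Ascoli theorem. Its fixed set is a totally geodesic surface, perpendicular to the singular locus, which moves by an isotopy. Thus each $X_t$ is the double of a structure on $Z$ of the required kind.

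Deforming from the given metric on $Z$ proves existence. For uniqueness, deform the doubles of two structures of angle $\theta$ to angle $2\pi$. By Mostow rigidity, the two resulting metrics on $Z$ are related by an isometry homotopic to the identity of $(Z,\partial Z)$. This isometry matches the two perpendicular geodesics in the homotopy class of $\tau$. Its double continues back along the deformation, by uniqueness of lifts. The continued isometries conjugate one reflection to the other, by the first paragraph, and so they restrict to an isometry between the two original structures on $Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ast} I. Agol, P. A. Storm, and W. P. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken $3$-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

\bibitem{belegradek} I. Belegradek, \emph{Lipschitz precompactness for closed negatively curved manifolds}, Proc. Amer. Math. Soc. \textbf{127} (1999), 1201--1208.

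\bibitem{bbcg} L. Bessi\`eres, G. Besson, G. Courtois, and S. Gallot, \emph{Differentiable rigidity under Ricci curvature lower bound}, Duke Math. J. \textbf{161} (2012), 29--67.

\bibitem{bcg95} G. Besson, G. Courtois, and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{bcg99} G. Besson, G. Courtois, and S. Gallot, \emph{Lemme de Schwarz r\'eel et applications g\'eom\'etriques}, Acta Math. \textbf{183} (1999), 145--169.

\bibitem{bh} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{chk} D. Cooper, C. D. Hodgson, and S. P. Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs 5, Mathematical Society of Japan, 2000.

\bibitem{deimling} K. Deimling, \emph{Nonlinear functional analysis}, Springer, 1985.

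\bibitem{elzenaar} A. Elzenaar, \emph{Changing topological type of compression bodies through cone manifolds}, arXiv:2411.17940.

\bibitem{fs} S. Francaviglia and A. Savini, \emph{Volume rigidity at ideal points of the character variety of hyperbolic $3$-manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020), 1325--1344.

\bibitem{fps} D. Futer, J. S. Purcell, and S. Schleimer, \emph{Effective bilipschitz bounds on drilling and filling}, Geom. Topol. \textbf{26} (2022), 1077--1188.

\bibitem{hamilton} E. Hamilton, \emph{Abelian subgroup separability of Haken $3$-manifolds and closed hyperbolic $n$-orbifolds}, Proc. London Math. Soc. (3) \textbf{83} (2001), 626--646.

\bibitem{hk98} C. D. Hodgson and S. P. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. \textbf{48} (1998), 1--59.

\bibitem{hk05} C. D. Hodgson and S. P. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. (2) \textbf{162} (2005), 367--421.

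\bibitem{hk08} C. D. Hodgson and S. P. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. \textbf{12} (2008), 1033--1090.

\bibitem{kojima} S. Kojima, \emph{Deformations of hyperbolic $3$-cone-manifolds}, J. Differential Geom. \textbf{49} (1998), 469--516.

\bibitem{mwyy} Y. Meng, B. Wu, T. Yang, and Y. Yang, \emph{On the volume conjectures for Dehn-filled $3$-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.

\bibitem{montcouquiol} G. Montcouquiol, \emph{Deformations of hyperbolic convex polyhedra and cone-$3$-manifolds}, Geom. Dedicata \textbf{166} (2013), 163--183.

\bibitem{mostow} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Stud. 78, Princeton University Press, 1973.

\bibitem{perelman} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

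\bibitem{soma} T. Soma, \emph{Degree-one maps between hyperbolic $3$-manifolds with the same volume limit}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2753--2772.

\bibitem{storm} P. A. Storm, \emph{The barycenter method on singular spaces}, Comment. Math. Helv. \textbf{82} (2007), 133--173.

\bibitem{thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem{viaggi} G. Viaggi, \emph{Linear volume bounds for drilling and filling}, arXiv:2602.10676.

\bibitem{weiss} H. Wei\ss, \emph{Global rigidity of $3$-dimensional cone-manifolds}, J. Differential Geom. \textbf{76} (2007), 495--523.

\bibitem{yoshida} K. Yoshida, \emph{Degeneration of $3$-dimensional hyperbolic cone structures with decreasing cone angles}, Conform. Geom. Dyn. \textbf{26} (2022), 182--193.

\end{thebibliography}

\end{document}
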